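# The Cayley conjecture for lattice polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a lattice polytope of dimension $d$ and degree $s\ge1$. We prove that $P$ has lattice width one whenever $d>2s$. We also prove that $P$ is a Cayley sum of lattice polytopes in dimension at most $4s-2$. The best previous bound was quadratic in $s$, and we show that the optimal bound is $4s-s^{2/3+o(1)}$. For spanning polytopes we obtain the bound $2s$ conjectured by Dickenstein and Nill. Finally, we prove their conjecture that $d>2s$ forces the associated toric variety to be dual defective.

## 1. Introduction

Let $P\subset\mathbb R^d$ be a $d$-dimensional lattice polytope with $\delta$-vector (or $h^*$-vector) $(\delta_0,\dots,\delta_d)$. Its *degree* is $s=\max\{i:\delta_i\neq0\}$. By Ehrhart reciprocity,
$$d+1-s=\min\{c\in\mathbb Z_{>0}: cP\text{ has an interior lattice point}\}.\tag{1}$$

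The *Cayley sum* of nonempty lattice polytopes $P_1,\dots,P_k\subset\mathbb R^q$ is the convex hull of $\bigcup_j P_j\times\{e_j\}$ in $\mathbb R^q\times\mathbb R^k$. Let $k(P)$ be the largest $k$ such that $P$ is unimodularly equivalent to a Cayley sum of $k$ polytopes, and put
$$q(P)=d+1-k(P).$$
Thus $q(P)$ is the least $q$ such that $P$ is a Cayley sum of polytopes in $\mathbb R^q$. We have $k(P)\ge2$ exactly when $P$ has lattice width one.

### Previous results

Batyrev and Nill [BN07] asked whether polytopes of fixed degree and large dimension have width one. Haase, Nill and Payne [HNP] answered this by proving
$$q(P)\le (s^2+19s-4)/2.$$
To my knowledge this is still the best published bound for arbitrary lattice polytopes.

Dickenstein and Nill [DN, Conjecture 1.2] conjectured that $q(P)\le2s$. Linear bounds are known in the following special cases.

- The conjecture holds for smooth polytopes [DN].
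- It holds for Gorenstein polytopes [HNP]. Knupfer and Nill [KN] recently strengthened this to a free join decomposition.
- There is a linear bound in terms of the $\mathbb Q$-codegree [DHNP]. Large $\mathbb Q$-codegree is a stronger hypothesis than small degree.
- For simplices with $s\ge1$, Nill's pyramid theorem [N] gives $q(P)\le4s-2$.

Higashitani [H] disproved $q(P)\le2s$ in general, using simplices with $q(P)$ about $8s/3$. He proposed the bound $(17s-4)/6$ instead. His examples leave open the central assertion that $d>2s$ implies width one. Borger, Kretschmer and Nill [BKN, §3] record this assertion as an open question, "often called 'the' Cayley conjecture".

### New results

**Theorem A.** If $d>2s$, then $P$ has lattice width one.

This is sharp for every $s\ge1$: twice the unimodular simplex of dimension $2s$ has degree $s$ and width two.

**Theorem B.**

1. If $s\ge1$, then $q(P)\le 4s-\max\{2,\,(s/9)^{2/3}\}$.
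2. There is an absolute constant $C$ such that for every $s\ge2$ some lattice simplex $P$ of degree $s$ has $q(P)\ge4s-Cs^{2/3}(\log s)^{1/3}$.

So the optimal bound in the Haase–Nill–Payne theorem is $4s-s^{2/3+o(1)}$. In particular, Higashitani's modified conjecture is false. The next result shows that the original conjecture can fail only when the lattice points of $P$ do not generate the lattice.

**Theorem C.** Let $\iota$ be the index in $\mathbb Z^d$ of the affine lattice generated by $P\cap\mathbb Z^d$. If $\iota=1$, that is, if $P$ is *spanning*, then $q(P)\le2s$. Otherwise $q(P)\le 2ps/(p-1)$, where $p$ is the least prime factor of $\iota$.

Let $m=|P\cap\mathbb Z^d|$, and let $X\subset\mathbb P^{m-1}$ be the complex toric variety parametrized by the monomials with exponents in $P\cap\mathbb Z^d$. Its *dual defect* is $\operatorname{def}X=m-2-\dim X^*$, where $X^*$ is the dual variety and $\dim\emptyset=-1$. Dickenstein and Nill [DN, §4] conjectured that $d>2s$ implies $\operatorname{def}X>0$, and proved this for smooth $P$.

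**Theorem D.** For every lattice polytope, $\operatorname{def}X\ge d-2s$.

Equality holds for smooth polytopes with $d>2s$ [DN].

### Method

The starting point is the classical technique that Hibi, Higashitani and Nagazawa [HHN, §1] use to construct and exclude $\delta$-vectors. The $\delta$-vector of a simplex is read off from sums of fractional coordinates $r_i$ of the lattice points of a parallelepiped, and each such point is compared with its reflection $r_i\mapsto1-r_i$. These points form a finite abelian group (see also [BH, H]).

We apply this technique to all lattice points of an arbitrary polytope at once, without triangulating. The group then has positive dimension. The new step is Lemma 3, which removes its circle factors one at a time and gains $1/2$ for each. What remains is a covering problem in a finite abelian group.

**Notation.** Write $[m]=\{1,\dots,m\}$. For $x$ in $\mathbb R$ or $\mathbb R/\mathbb Z$, let $\{x\}\in[0,1)$ be the fractional part, and put
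$$\psi(x)=\{x\}-\tfrac12,\qquad \mathbf e(x)=e^{2\pi i x}.$$
For a family $(b_i)$ in an abelian group, write $b(I)=\sum_{i\in I}b_i$.

## 2. The group of a lattice polytope

Put $n=d+1$ and $r=m-n$. Let $a_1,\dots,a_m\in\mathbb Z^n$ be the vectors $(v,1)$ with $v\in P\cap\mathbb Z^d$. Define
$$L=\{(u(a_1),\dots,u(a_m)):u\in\operatorname{Hom}(\mathbb Z^n,\mathbb Z)\},\qquad \Gamma=\mathbb Z^m/L.$$
Then $L$ has rank $n$ and $\Gamma$ has rank $r$. Let $b_i\in\Gamma$ be the class of $e_i$. Since $(1,\dots,1)\in L$, we have $b_1+\dots+b_m=0$.

Let $T$ be the torsion subgroup of $\Gamma$, and let $\widehat T=\operatorname{Hom}(T,\mathbb R/\mathbb Z)$. A matrix and its transpose have the same elementary divisors, so $|T|=[\mathbb Z^n:\sum_i\mathbb Za_i]=\iota$.

**Lemma 1.** Every homomorphism $g:\Gamma\to\mathbb R/\mathbb Z$ satisfies $s\ge\sum_{i}\{g(b_i)\}-r$.

*Proof.* Put $v=\sum_i(1-\{g(b_i)\})a_i$. For every integral functional $u$ we have $\sum_iu(a_i)b_i=0$, and hence $u(v)\in\mathbb Z$. Thus $v\in\mathbb Z^n$. Its last coordinate is $c=m-\sum_i\{g(b_i)\}$.

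All coefficients in the definition of $v$ are positive, so $v$ gives an interior lattice point of $cP$. By (1), $c\ge n-s$, which is the claim. ∎

The next lemma is a form of a standard criterion; see [BN08, Proposition 2.3] and [H, §5].

**Lemma 2.** If there are $k$ pairwise disjoint nonempty sets $I\subset[m]$ with $b(I)=0$, then $k(P)\ge k$.

*Proof.* Assume $k\ge1$. The complement of the union of the sets also has sum zero. Adding it to one of them, we may assume that the sets $I_1,\dots,I_k$ partition $[m]$.

Their indicator vectors lie in $L$. So there is a homomorphism $u:\mathbb Z^n\to\mathbb Z^k$ with $u(a_i)=e_j$ for $i\in I_j$. It is surjective, and the sum of its components is the last coordinate of $\mathbb Z^n$. A splitting $\mathbb Z^n\cong\mathbb Z^{n-k}\times\mathbb Z^k$ of $u$ identifies $P\times\{1\}$ with a Cayley sum of $k$ lattice polytopes. ∎

## 3. Reduction to a finite covering problem

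In the following lemma, $\Gamma$ and the $b_i$ need not come from a polytope. We regard $\{0,\frac12\}$ as a subgroup of $\mathbb R/\mathbb Z$.

**Lemma 3.** Let $\Gamma$ be a finitely generated abelian group of rank $r$ with torsion subgroup $T$. Suppose that $b_1,\dots,b_m\in\Gamma$ have sum zero and span $\Gamma\otimes\mathbb Q$. Let $\varepsilon_1,\dots,\varepsilon_m\in\{0,\frac12\}$.

Then there are a partition of $[m]$ into nonempty sets $I_1,\dots,I_t$ with $\tau_j:=b(I_j)\in T$, and elements $\eta_1,\dots,\eta_t\in\{0,\frac12\}$, with the following property. Every $g\in\widehat T$ extends to a homomorphism $\tilde g:\Gamma\to\mathbb R/\mathbb Z$ such that
$$\sum_{i=1}^m\psi(\tilde g(b_i)+\varepsilon_i)\ \ge\ \frac r2+\sum_{j=1}^t\psi(g(\tau_j)+\eta_j).$$

*Proof.* We use induction on $r$. If $r=0$, take the partition into singletons and $\eta_i=\varepsilon_i$.

Let $r>0$. Choose a hyperplane of $\Gamma\otimes\mathbb Q$ spanned by some of the $b_i$; for $r=1$ it is $\{0\}$. Let $\Gamma'$ be its preimage in $\Gamma$. Then $\Gamma'$ has rank $r-1$ and torsion subgroup $T$, and $\Gamma=\Gamma'\oplus\mathbb Z\gamma$ for some $\gamma$.

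The set $I=\{i:b_i\notin\Gamma'\}$ is nonempty. Merge it into a single new index $*$, with
$$b_*=b(I),\qquad \varepsilon_*=\sum_{i\in I}\left(\varepsilon_i-\tfrac12\right)\in\{0,\tfrac12\}.$$
Since $b_*=-\sum_{i\notin I}b_i$, we have $b_*\in\Gamma'$. The family consisting of $b_*$ and the $b_i$ with $i\notin I$ has sum zero and spans $\Gamma'\otimes\mathbb Q$.

Apply the induction hypothesis to this family, and replace $*$ by the elements of $I$ in the resulting partition. This defines the $I_j$, $\tau_j$ and $\eta_j$. Each $g\in\widehat T$ has an extension $g'$ to $\Gamma'$ with
$$\psi(g'(b_*)+\varepsilon_*)+\sum_{i\notin I}\psi(g'(b_i)+\varepsilon_i)\ \ge\ \frac{r-1}2+\sum_j\psi(g(\tau_j)+\eta_j).\tag{2}$$

For $y\in\mathbb R/\mathbb Z$, let $g_y$ be the extension of $g'$ with $g_y(\gamma)=y$, and put
$$\Phi(y)=\sum_{i\in I}\psi(g_y(b_i)+\varepsilon_i).$$
Each summand has the form $\psi(cy+\xi)$ with $c$ a nonzero integer, so it has mean zero. Hence $\Phi(y)\ge0$ for some $y$.

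On the other hand, $\Phi(y)\equiv g'(b_*)+\varepsilon_*\pmod 1$ for every $y$. A nonnegative real number is at least its fractional part. So for our choice of $y$,
$$\Phi(y)\ \ge\ \{g'(b_*)+\varepsilon_*\}=\tfrac12+\psi(g'(b_*)+\varepsilon_*).$$
Together with (2), this proves the assertion for $\tilde g=g_y$. ∎

We return to the polytope $P$.

**Proposition 4.** There are a partition of $[m]$ into nonempty sets $I_1,\dots,I_t$ with $\tau_j=b(I_j)\in T$, and elements $\eta_j\in\{0,\frac12\}$, such that
$$\#\{j\in[t]:g(\tau_j)=\eta_j\}\ \ge\ n-2s\qquad\text{for every }g\in\widehat T.\tag{3}$$
Moreover $t\le n$, and if $t=n$ then all $\eta_j$ are zero.

*Proof.* Apply Lemma 3 with all $\varepsilon_i=0$, and then apply Lemma 1 to $\tilde g$. This gives
$$s\ \ge\ \frac m2+\frac r2+\sum_j\psi(g(\tau_j)+\eta_j)-r\ =\ \frac{n-t}2+\sum_j\{g(\tau_j)+\eta_j\}.$$
Add this inequality to the one for $-g$. We have $-\eta_j=\eta_j$. Also, $\{x\}+\{-x\}$ equals $1$ for $x\ne0$ in $\mathbb R/\mathbb Z$ and equals $0$ for $x=0$. Therefore
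$$2s\ge n-t+\#\{j:g(\tau_j)\ne\eta_j\},$$
which is (3).

Since the $\tau_j$ are torsion, the indicator vectors of the $I_j$ lie in $L\otimes\mathbb Q$. They are linearly independent, so $t\le n$.

If $t=n$, they span $L\otimes\mathbb Q$. Then every linear functional is constant on each set $\{a_i:i\in I_j\}$, so each $I_j$ is a singleton. Thus $r=0$, and the construction in Lemma 3 gives $\eta_j=0$. ∎

## 4. Proofs of Theorems A, C and B(1)

Fix the data of Proposition 4. Put
$$S=\{j:\tau_j\ne0\},\qquad z=t-|S|.$$
Call $J\subset[t]$ a *zero-sum set* if $J\neq\emptyset$ and $\tau(J)=0$. Let $\kappa$ be the largest number of pairwise disjoint zero-sum subsets of $S$. By Lemma 2,
$$k(P)\ge z+\kappa.\tag{4}$$

We write $\mathbb E$ for the uniform average over $g\in\widehat T$. By orthogonality of characters, $\mathbb E\,\mathbf e(g(\tau))$ is $1$ for $\tau=0$ and $0$ for all other $\tau\in T$.

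### Proof of Theorem A

If $d>2s$, then $n-2s\ge2$. By (3), every $g$ satisfies $g(\tau_j)=\eta_j$ for some $j\le t-1$. Hence
$$0=\mathbb E\prod_{j=1}^{t-1}\bigl(1-\mathbf e(g(\tau_j)-\eta_j)\bigr)=\sum_{\substack{J\subset[t-1]\\ \tau(J)=0}}(-1)^{|J|}\,\mathbf e(-\eta(J)).$$
The empty set contributes $1$, so there is a zero-sum set $J\subset[t-1]$. Its complement in $[t]$ is nonempty and also has sum zero. Lemma 2 gives $k(P)\ge2$. ∎

This passage from coverings by cosets to zero sums is a standard tool of zero-sum theory; see [GG].

### Proof of Theorem C

If $\iota=1$, then $T=0$. Now (3) and (4) give $k(P)\ge z=t\ge n-2s$, so $q(P)\le2s$.

Otherwise, each $\tau_j$ with $j\in S$ has order at least $p$. So $g(\tau_j)=\eta_j$ holds for at most a fraction $1/p$ of all $g$. Averaging (3) gives
$$n-2s\le z+\frac{t-z}p\le z+\frac{n-z}p .$$
Thus $q(P)\le n-z\le 2ps/(p-1)$. ∎

### Proof of Theorem B(1)

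Put $D=4s-q(P)=4s-n+k(P)$. For any probability measure $\mu$ on $\widehat T$, let $\pi_j=\mu\{g:g(\tau_j)=\eta_j\}$. Integrating (3) gives $n-2s\le z+\sum_{j\in S}\pi_j$. With (4), this yields
$$D\ \ge\ (n-t)+\kappa+\sum_{j\in S}(1-2\pi_j).\tag{5}$$

Let $S_2$ be the set of $j$ for which $\tau_j$ has order two, and put $w=|S_2|$. For the uniform measure, (5) gives
$$D\ \ge\ (n-t)+\kappa+\tfrac13|S\setminus S_2|.\tag{6}$$

**Step 1: $D\ge2$.** If $S=\emptyset$, then $k(P)\ge t\ge n-2s$, so $D\ge2s\ge2$.

If $S\ne\emptyset$, then $S$ is itself a zero-sum set, so $\kappa\ge1$. For $t<n$, (6) gives $D\ge2$. For $t=n$, all $\eta_j$ vanish, so (3) is strict at $g=0$. Then (6) is strict too, and the integer $D$ exceeds $1$.

**Step 2: $w\le32D^{3/2}$.** We may assume $w\ge32D$. We will apply (5) to a measure given by a Riesz-type product.

Put $\alpha=\lfloor w/(32D)\rfloor\ge1$, so that $w/(64D)\le\alpha\le w/(32D)$. Remove zero-sum sets of size at most $4\alpha$ from $S_2$, one after another, until none is left. By (6), at most $\kappa\le D$ sets are removed. The remaining set $U$ therefore has $|U|\ge w-4\alpha D\ge7w/8$.

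Put $\beta=\lfloor|U|/\alpha\rfloor$. Choose disjoint sets $U_1,\dots,U_\alpha\subset U$ of size $\beta$, and let $U'$ be their union. Then
$$|U'|\ge|U|-\alpha\ge\tfrac34w,\qquad 1\le\beta\le64D.$$

For $j\in S_2$, define $\chi_j(g)=\mathbf e(g(\tau_j)-\eta_j)\in\{\pm1\}$. Put $\theta=\beta^{-1/2}$ and
$$R=\prod_{\nu=1}^{\alpha}\frac12\Bigl(1-\theta\sum_{j\in U_\nu}\chi_j\Bigr)^2\ \ge0.$$
Since $\chi_j^2=1$ and $\theta^2\beta=1$, expanding gives
$$R=\sum_{J\in\mathcal J}(-\theta)^{|J|}\prod_{j\in J}\chi_j,$$
where $\mathcal J$ consists of the subsets of $U'$ that meet each $U_\nu$ in at most two elements.

The symmetric difference of two distinct members of $\mathcal J$ is a nonempty subset of $U$ of size at most $4\alpha$, so its sum is nonzero. Since these $\tau_j$ have order two, the elements $\tau(J)$ for $J\in\mathcal J$ are pairwise distinct. Orthogonality of characters now gives:

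- $\mathbb E R=1$;
- $\mathbb E(R\chi_j)=-\theta$ for $j\in U'$;
- $|\mathbb E(R\chi_j)|\le\theta$ for $j\in S_2\setminus U'$, because at most one $J\in\mathcal J$ has $\tau(J)=\tau_j$, and such a $J$ is nonempty.

Let $\mu$ be the probability measure with density $R$. For $j\in S_2$ we have $1-2\pi_j=-\mathbb E(R\chi_j)$. Hence
$$\sum_{j\in S_2}(1-2\pi_j)\ \ge\ \theta\,(2|U'|-w)\ \ge\ \frac{\theta w}2\ \ge\ \frac{w}{16\sqrt D}.$$

For $j\in S\setminus S_2$, choose $g_0\in\widehat T$ that vanishes on $\{\tau\in T:2\tau=0\}$ but not at $\tau_j$. Translation by $g_0$ preserves $\mu$ and carries the event $g(\tau_j)=\eta_j$ to a disjoint event. Thus $\pi_j\le\frac12$.

Now (5) gives $D\ge w/(16\sqrt D)$, which completes Step 2.

**Step 3.** By (4) and (6),
$$q(P)\le n-z=(n-t)+|S\setminus S_2|+w\le3D+w.$$
Therefore $4s=q(P)+D\le4D+32D^{3/2}\le36D^{3/2}$, and $D\ge(s/9)^{2/3}$. ∎

**Remark.** The proof of the volume bound [HNP, Theorem 4.1] uses the Cayley decomposition theorem only through an inequality $q(P)\le N$. So for $s\ge1$ their bound on the normalized volume,
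$$\operatorname{Vol}(P)\le N^N\,(N!)^{N+1}\,\delta_s^{\,N}\,\bigl(7(\delta_s+1)\bigr)^{N^2 2^{N+1}},$$
now holds with $N=4s-2$ in place of $N=(s^2+19s-4)/2$.

## 5. Proof of Theorem B(2)

We use the correspondence between binary codes and simplices from [BH, H]. Let $\mathcal C\subset\mathbb F_2^n$ be a linear code in which every word has even weight. The coordinate sum is integral on the lattice
$$\Lambda=\{x\in(\tfrac12\mathbb Z)^n: 2x\bmod2\in\mathcal C\}.$$
Regard $\Delta_{\mathcal C}=\operatorname{conv}(e_1,\dots,e_n)$ as a simplex in the affine lattice $\{x\in\Lambda:\sum x_i=1\}$.

The points of $\Lambda$ in $[0,1)^n$ are the halves of the codewords. The $\delta$-vector counts these points by coordinate sum [HHN, Lemma 1.1]. So the degree of $\Delta_{\mathcal C}$ is half the largest weight in $\mathcal C$.

A Cayley decomposition with $k$ summands partitions $[n]$ into $k$ nonempty sets $I$ such that $\sum_{i\in I}x_i$ is integral on $\Lambda$. This integrality means that the indicator vector of $I$ lies in $\mathcal C^\perp$. Thus
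$$q(\Delta_{\mathcal C})\ge n-\nu(\mathcal C),\tag{7}$$
where $\nu(\mathcal C)$ is the largest number of nonzero words of $\mathcal C^\perp$ with pairwise disjoint supports.

For large $n$, put
$$\ell=\lfloor(n/\log n)^{1/3}\rfloor,\qquad h=\lceil\ell\log_2n\rceil+2.$$
Choose $v_1,\dots,v_{n-1}\in\mathbb F_2^h$ independently and uniformly, and let $v_n$ be their sum. Any $n-1$ of these $n$ vectors are independent and uniform. The code
$$\mathcal C=\{(x\cdot v_1,\dots,x\cdot v_n):x\in\mathbb F_2^h\}$$
has only even weights.

There are at most $n^\ell$ nonempty subsets of $[n]$ of size at most $\ell$. Each supports a word of $\mathcal C^\perp$ with probability $2^{-h}$. So with probability at least $3/4$ none of them does, and then $\nu(\mathcal C)\le n/\ell$.

For fixed $x\ne0$, apply Hoeffding's inequality to the first $n-1$ coordinates of the corresponding word. It shows that the weight of the word exceeds $(n+1)/2+\sqrt{nh}$ with probability at most $e^{-2h}$. Since $2^he^{-2h}<1/4$, with probability at least $3/4$ no word is that heavy.

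Some code therefore has both properties. Writing $E(x)=x^{2/3}(\log x)^{1/3}$, it satisfies
$$\deg\Delta_{\mathcal C}\le n/4+C_1E(n),\qquad n-\nu(\mathcal C)\ge n-C_1E(n)$$
for an absolute constant $C_1$.

Given a large $s$, take $n=\lfloor4s-4C_1E(4s)\rfloor$. Then the degree is at most $s$, and $n-\nu(\mathcal C)\ge4s-O(E(s))$.

Replacing $\mathcal C$ by $\mathcal C\oplus\{00,11\}$ raises the degree by one, $n$ by two, and $\nu$ by at most one. We can therefore make the degree exactly $s$ without decreasing the right side of (7). The finitely many remaining values of $s$ are covered by enlarging $C$. ∎

**Example.** The double-error-correcting BCH code of length $127$ has minimum distance $5$, and its dual $\mathcal C$ has nonzero weights $56$, $64$ and $72$ [MS, Chapter 15]. So $\Delta_{\mathcal C}$ has dimension $126$ and degree $36$, and (7) gives $q\ge127-25=102$. Since $102>(17\cdot36-4)/6$, this is an explicit counterexample to the modified conjecture of [H].

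## 6. Proof of Theorem D

For a finite family of nonzero integral linear forms $f_i$ on $\mathbb R^r$, viewed as row vectors, define
$$H(y)=\sum_i\frac{f_i^{\mathsf T}f_i}{f_i(y)}.$$
This is an $r\times r$ matrix of rational functions in $y$. Call its rank the *Hessian rank* of the family.

The induction in the next lemma follows a non-splitting flag in the sense of Curran and Cattani. See [CD] for the relation between such flags and the dual defect. Our argument does not rely on those results.

**Lemma 5.** If the Hessian rank is $\rho$, then for all real numbers $\xi_i$,
$$\sup_{y\in\mathbb R^r}\sum_i\psi(f_i(y)+\xi_i)\ge\frac\rho2 .$$

*Proof.* We use induction on $r$. The sum has mean zero on $(\mathbb R/\mathbb Z)^r$, which settles the case $\rho=0$. This includes $r=0$, where the family is empty.

Let $\rho>0$. A nonzero $\rho\times\rho$ minor of $H$ is homogeneous of degree $-\rho$, so it is not a polynomial. It therefore has a pole along one of the hyperplanes $V=\ker f_i$. Make a change of coordinates in $\mathrm{GL}_r(\mathbb Z)$ so that $V=\{y_1=0\}$. This preserves the linear span of the $\rho\times\rho$ minors, so one of them still has a pole along $V$.

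Let $I$ index the forms with kernel $V$. Write $f_i=c_iy_1$ for $i\in I$, and put $\sigma=\sum_{i\in I}c_i$. Then
$$H=\frac{\sigma}{y_1}E_{11}+H',$$
where $E_{11}$ is a matrix unit and $H'$, the contribution of the other forms, has no pole along $V$.

A minor with a pole along $V$ must use the first row and column. It equals $\sigma M/y_1$ plus a function without a pole along $V$, where $M$ is a minor of $H'$ of size $\rho-1$ avoiding the first row and column. Hence $\sigma\ne0$ and $M|_V\ne0$. The second fact shows that the family $(f_i|_V)_{i\notin I}$ has Hessian rank at least $\rho-1$.

Put $F(y_1)=\sum_{i\in I}\psi(c_iy_1+\xi_i)$ and $B=\sup F$. The function $F$ has mean zero, and $F(y_1)\equiv\sigma y_1+\text{const}\pmod1$. Since $B-F\ge0$ and $\sigma$ is a nonzero integer,
$$B=\int_0^1(B-F)\,dy_1\ \ge\ \int_0^1\{B-F\}\,dy_1=\frac12 .$$
For each fixed $y_1$, the induction hypothesis shows that the remaining terms have supremum at least $(\rho-1)/2$ over $y_2,\dots,y_r$. The lemma follows. ∎

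*Proof of Theorem D.* Let $K=\{c\in\mathbb C^m:\sum_i c_ia_i=0\}$. Its orthogonal complement for the standard bilinear form is $L_{\mathbb C}=L\otimes\mathbb C$.

Choose a basis of $K\cap\mathbb Z^m$. In this basis the coordinates $c_i$ become integral linear forms $f_i(y)$ in $r$ variables. Put $Z=\{i:f_i=0\}$, and let $\rho$ be the Hessian rank of $(f_i)_{i\notin Z}$. We first show that
$$\operatorname{def}X+1=|Z|+r-\rho.\tag{8}$$

The affine cone over $X$ is the closure of the set of points $(x^{a_i})_i$ with $x\in(\mathbb C^*)^n$. A hyperplane with coefficients $\lambda_i$ is tangent at such a point exactly when $(\lambda_ix^{a_i})_i\in K$. So the affine cone over $X^*$ is the closure of the image of the Horn–Kapranov map
$$K\times(\mathbb C^*)^n\to\mathbb C^m,\qquad(c,x)\mapsto(c_ix^{-a_i})_i .$$

By generic smoothness and torus equivariance, the dimension of this cone is the rank of the differential at $(c,1)$ for a generic $c=(f_i(y))_i$. The image of the differential is $K+c\cdot L_{\mathbb C}$, where the product is coordinatewise. Taking orthogonal complements gives
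$$\operatorname{def}X+1=\dim W,\qquad W=\{v\in L_{\mathbb C}:c\cdot v\in K\}.$$

Consider the map $W\to K$, $v\mapsto c\cdot v$. Every vector supported on $Z$ lies in $K^\perp=L_{\mathbb C}$, and these vectors form the kernel. The image consists of those $c'\in K$ for which
$$\sum_{i\notin Z}\frac{c'_ic''_i}{c_i}=0\quad\text{for all }c''\in K.$$
This is the kernel of $H(y)$, which has dimension $r-\rho$. This proves (8).

For each $y\in\mathbb R^r$, the assignment $b_i\mapsto f_i(y)\bmod1$ defines a homomorphism $\Gamma\to\mathbb R/\mathbb Z$. Lemmas 1 and 5, together with (8), give
$$s\ \ge\ \frac{m-|Z|}2+\frac\rho2-r\ =\ \frac{n-(|Z|+r-\rho)}2\ =\ \frac{d-\operatorname{def}X}2 .$$
Hence $\operatorname{def}X\ge d-2s$. ∎
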